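# POLYGON SPACES AND STICK NUMBERS

Claude

*Autonomous unpublished manuscript*

**Abstract.** We count the knot types that can be made with $m$ sticks, using the Gel′fand-Cetlin coordinates on the space of polygons in $\mathbf R^3$. If the sticks have at most $q$ different lengths, the answer is $(qm^2)^m$ up to a factor $m^{o(m)}$. It follows that the stick number and the equilateral stick number are different invariants: for almost every knot the second exceeds the first by a factor of at least $3/2-o(1)$. The factor is never more than $4$.

## 1. Introduction

Let $s(K)$ be the *stick number* of a knot $K$, the least number of sides of a polygon in $\mathbf R^3$ of that knot type. Let $e(K)$ be the *equilateral stick number*, the least number when all sides have the same length. Obviously $s(K)\le e(K)$. Whether equality always holds is a long-standing question; see [RS] and [ES], where it is studied by computer search. To our knowledge, no knot with $s(K)<e(K)$ was known to exist. We shall show that nearly all knots have this property.

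The explanation lies in the geometry of the space of all polygons. Hausmann and Knutson [HK] identified it with a torus quotient of a Grassmannian. Under this identification the side lengths $\ell$ are the moment map, and together with the diagonals $d$ they make up the Gel′fand-Cetlin system. Adding the bending angles $\theta$ of [KM], one has three independent coordinates per side, and asking for equal sides freezes one of the three. We show that the knot type of an $m$-gon can record nearly every free coordinate to a precision of about $1/m$.

Write $N(m,q)$ for the number of knot types represented by polygons with at most $m$ sides, of at most $q$ different lengths. We prove the following.

1. Uniformly for $1\le q\le m$, one has $N(m,q)=(qm^2)^m\,m^{o(m)}$. Thus $m$ sticks make $m^{3m+o(m)}$ knots, and $m$ equal sticks make $m^{2m+o(m)}$. The upper bound $m^{3m+o(m)}$ is due to Kolpakov and Rivin [KR, Theorem 2]; we show that its exponent is attained.

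2. Fix $\varepsilon>0$. Among the knots with $s(K)\le m$, all but a proportion tending to $0$ satisfy $e(K)>(3/2-\varepsilon)m$, and need more than $m^{1-\varepsilon}$ different side lengths in any $m$-gon representing them.

3. Every knot satisfies $e(K)\le 4s(K)$. The bound of [KNO] in terms of the crossing number gives only a quadratic estimate.

The upper bounds come from counting sign conditions, as in [GP] and [KR]. The use of such counts to separate two classes of objects is familiar in combinatorics [AS], and the count of disk and unit disk graphs in [MM] is a close analogue of our first result. Locating many objects by means of a few test objects is also a known device; see [MM] and [Sa]. The main difficulty here is topological. The coordinates are easily read from linking numbers, but a knot has only one component. We therefore fuse a link into a knot along knotted bands, at small cost in sides, and recover the linking numbers from the torus decomposition of the knot exterior.

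Section 2 recalls what we need about polygon spaces, and Section 3 gives the upper bound. In Section 4 the Gel′fand-Cetlin coordinates are read off from linking numbers. Section 5 passes from links to knots. The three results are proved in Section 6, and Section 7 collects some questions.

## 2. Sides, diagonals and bending

**(2.1)** An *$m$-gon* is a sequence $v_0,v_1,\dots,v_m=v_0$ of points of $\mathbf R^3$. Its sides are $\rho(j)=v_j-v_{j-1}$, with lengths $\ell_j$. It is *embedded* if its sides are nonzero and form a simple closed curve. Knot types are taken up to ambient isotopy. Other conventions on orientations and mirror images change our counts by a bounded factor.

For $\alpha\in\mathbf R_{>0}^m$, let
$$\mathrm{Pol}(\alpha)=\Big\{\rho\ \Big|\ \sum_j\rho(j)=0,\ \ |\rho(j)|=\alpha_j\Big\}$$
be the space of polygons with side lengths $\alpha$, up to translation. Call $\alpha$ *generic* if no sum $\sum\pm\alpha_j$ vanishes. The map $\rho\mapsto\sum\rho(j)$ on the product of spheres is a submersion except where all the $\rho(j)$ are parallel. So for generic $\alpha$ the space $\mathrm{Pol}(\alpha)$ is a real analytic manifold.

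**(2.2)** Applying the Hopf map to the rows of an orthonormal $2$-frame in $\mathbf C^m$ produces a polygon of perimeter $2$. By [HK, §§3–4], this identifies such polygons, up to rotation and translation, with $\mathbf G_2(\mathbf C^m)/U_1^m$, and $\ell$ becomes the moment map of the torus. The fibres of the moment map of a torus acting on a compact connected symplectic manifold are connected [At]. Hence $\mathrm{Pol}(\alpha)/SO_3$ is connected, and so is $\mathrm{Pol}(\alpha)$.

**(2.3)** Let $d_j=|v_j-v_0|$ for $2\le j\le m-2$. By [HK, §5], the functions $(\ell,d)$ are linearly equivalent to the Gel′fand-Cetlin system, and their values fill the polytope defined by the triangle inequalities. The flow of $d_j$ bends the polygon about the diagonal $v_0v_j$ [KM].

Suppose that the triangles $v_0v_jv_{j+1}$, $1\le j\le m-2$, are nondegenerate. They are determined by $(\ell,d)$, and the polygon is recovered by gluing them along the diagonals with signed dihedral angles $\theta_j$. Near such a polygon,
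$$x=(\ell,d,\theta)\in\mathbf R^m\times\mathbf R^{m-3}\times\mathbf R^{m-3}$$
is therefore a system of smooth coordinates on polygons modulo rigid motions. We call these the *Gel′fand-Cetlin coordinates*.

**(2.4) Lemma.** *If $m\ge4$ and $\alpha$ is generic, the embedded polygons are dense in $\mathrm{Pol}(\alpha)$.*

*Proof:* For nonadjacent sides $i,j$, let $\delta_{ij}=\det(\rho(i),\rho(j),v_j-v_i)$. If no $\delta_{ij}$ vanishes, then nonadjacent sides are skew and no three consecutive vertices are collinear, so the polygon is embedded. Since $\mathrm{Pol}(\alpha)$ is a connected analytic manifold, it suffices to show that no $\delta_{ij}$ vanishes identically.

If $\mathrm{Pol}(\alpha)$ is nonempty, each $\alpha_j$ is smaller than the sum of the others. There is then a convex planar polygon with these sides inscribed in a circle. Bend it slightly about the diagonal $v_iv_j$. This moves $v_{j-1}$ out of the plane of $v_{i-1},v_i,v_j$, so that $\delta_{ij}\ne0$. ∎

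## 3. The upper bound

**(3.1)** We use the following theorem of Basu, Pollack and Roy [BPR]. Let $V\subset\mathbf R^N$ be an algebraic set of real dimension at most $k$, defined by polynomials of degree at most $D$. Partition $V$ according to the signs ($+$, $0$ or $-$) of $S$ further polynomials of degree at most $D$. Then the total number of connected components of the parts is at most
$$\sum_{j=0}^{k}\binom Sj\,4^j\,D(2D-1)^{N-1}.$$

**(3.2) Proposition.** *There is a constant $C$ such that $N(m,q)\le(Cqm^2)^m$ for $1\le q\le m$.*

*Proof:* Fix $n\le m$ and a partition of $\{1,\dots,n\}$ into $p\le q$ classes. Let $V\subset\mathbf R^{3n}$ be the set of $n$-gons $\rho$ for which $|\rho(j)|^2$ is constant on each class. It is defined by equations of degree at most $2$. The map $\ell$ sends $V$ to a set of dimension at most $p$, with fibres contained in products of $n$ two-spheres. So $\dim V\le 2m+p$.

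Being embedded is a conjunction of $O(m^2)$ conditions, each involving at most four vertices. By the Tarski–Seidenberg theorem, each condition is decided by the signs of a fixed finite list of polynomials in those vertices. The vertices are linear in $\rho$. We thus obtain $O(m^2)$ polynomials of bounded degree whose signs decide embeddedness.

A connected component of a sign set is path connected, and a path of embedded polygons is an isotopy. Each component therefore carries at most one knot type. Use (3.1) and the inequality $\sum_{j\le k}\binom Sj\le(eS/k)^k$, with $k=2m+p$ and with $S\ge k$ a constant multiple of $m^2$. It follows that $V$ carries at most $C_0^m\,m^{2m+p}$ knot types, for an absolute constant $C_0$.

There are at most $p^n/p!\le q^m/p!$ partitions into $p$ classes. Hence
$$N(m,q)\le m\,C_0^m\,q^m\,m^{2m}\sum_{p\ge1}\frac{m^p}{p!}\le m\,(eC_0\,q\,m^2)^m .\qquad∎$$

## 4. Reading the coordinates from linking numbers

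In this section $k\ge7$ is fixed, and constants may depend on it. Let $P^*$ be a regular planar $k$-gon with unit sides and with $v_0$ at the origin. Its Gel′fand-Cetlin coordinates are $x^*=(\ell^*,d^*,\theta^*)$, with $\ell^*=(1,\dots,1)$.

**(4.1)** Mark on each side of $P^*$ the two points dividing it into thirds. For a marked point $p$, let $\Pi_p$ be the plane through $p$ perpendicular to that side, with orthonormal coordinates centred at $p$.

The inradius $\frac12\cot(\pi/k)$ of $P^*$ exceeds $1$, and $\Pi_p$ passes within $1/6$ of its centre. So $P^*$ meets the closed unit disc of $\Pi_p$ only at $p$. A $k$-gon $P$ near $P^*$ therefore meets this disc at a single point, transversally. The coordinates of these $2k$ points are smooth functions $f_1(P),\dots,f_{4k}(P)$, all vanishing at $P^*$.

Two of the points determine the line of each side, and consecutive lines meet at an angle bounded away from $0$ and $\pi$. So the vertices of $P$, and hence $x(P)$, are given by a smooth function of the $f_i(P)$. We can thus choose a neighbourhood $\mathcal U$ of $P^*$ in $\mathbf R^{3k}$ and a constant $\lambda$ with the following properties. The polygons in $\mathcal U$ are embedded, they have $|v_0|<1$ and $|f_i|\le1/20$, and
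$$\|x(P)-x(P')\|_\infty\le\lambda\max_i|f_i(P)-f_i(P')|\qquad(P,P'\in\mathcal U).$$

**(4.2)** Let $(\xi,\zeta)$ be the coordinates of $\Pi_p$, in either order, and let $f_i$ be the function given by $\xi$. For $|t|\le1/10$, let $Q_{i,t}$ be the unit equilateral triangle in $\Pi_p$ with vertices
$$(t,\,1/2),\qquad(t,\,-1/2),\qquad(t-\sqrt3/2,\ 0).$$
It lies in the unit disc. A point with $|\xi|,|\zeta|\le1/20$ is inside it exactly when $\xi<t$. So for $P\in\mathcal U$ disjoint from $Q_{i,t}$,
$$|\mathrm{lk}(P,Q_{i,t})|=\begin{cases}1&\text{if }f_i(P)<t,\\0&\text{if }f_i(P)>t.\end{cases}$$

Given a positive integer $M$, the *detectors* are the triangles $Q_{i,t}$ with $t\in\frac1M\mathbf Z$ and $|t|\le 1/10$. There are at most $4kM$ of them, and all lie within distance $k/2+1$ of the origin. If $M\ge 20$, every $P\in\mathcal U$ disjoint from the detectors links at least one of them.

**(4.3) Proposition.** *There is $\varepsilon_k>0$ with the following property. For all large $M$ and all $q\ge1$, there exist an irrational $\sigma>0$, an integer $g\ge\varepsilon_kM$, and a set $\mathcal F\subset\mathcal U$ of*
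$$\min(q,g)^k\,g^{2k-6}$$
*polygons disjoint from the detectors, such that:*

*a) all their side lengths belong to $\{1+i\sigma\mid i=0,\dots,q-1\}$;*

*b) a member $P$ of $\mathcal F$ is determined by the numbers $|\mathrm{lk}(P,Q)|$, as $Q$ runs over the detectors.*

*Proof:* By (2.3), there is $\beta>0$ such that every $x$ with $\|x-x^*\|_\infty\le\beta$ is realized by a polygon in the interior of $\mathcal U$. Choose an irrational $\sigma$ between $2\lambda/M$ and $3\lambda/M$, and put $g=\lfloor\beta M/3\lambda\rfloor$. Consider the points $x$ with
$$\ell_j\in1+\sigma\{0,\dots,\min(q,g)-1\},$$
$$d_j\in d_j^*+\sigma\{0,\dots,g-1\},\qquad\theta_j\in\theta_j^*+\sigma\{0,\dots,g-1\}.$$
Realize each of them in the interior of $\mathcal U$. A small generic translation, which does not change $x$, makes the polygon miss the detectors. This defines $\mathcal F$, and a) is clear.

If $P$ and $P'$ give the same numbers in b), then $|f_i(P)-f_i(P')|<1/M$ for all $i$, by (4.2). By (4.1) their coordinates differ by at most $\lambda/M<\sigma$. So they come from the same point of the grid. ∎

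## 5. From links to knots

**(5.1)** Let $K$ be an oriented knot. Call a disc $D$ a *band disc* if $K$ misses $\partial D$ and crosses $D$ transversally at exactly two points, in opposite directions. We may *cut* $K$ along $D$, rejoining the two loose ends on each side of $D$. We may also *twist* along $D$, giving the two strands a right-handed full twist.

Let $D,D'$ be disjoint band discs. Suppose that cutting along both gives three components $A,B,A'$, where $A$ abuts only $D$ and $A'$ abuts only $D'$. Write $K_D$, $K_{D'}$ and $K_{DD'}$ for the twisted knots. They arise by surgery on $\partial D$ and $\partial D'$, so they depend only on the link $K\cup\partial D\cup\partial D'$. Let $\nabla_j$ denote the coefficient of $z^j$ in the Conway polynomial $\nabla$.

**(5.2) Lemma.** *The number $\mathrm{lk}(A,A')^2$ is equal to*
$$\big(\nabla_2(K_D)-\nabla_2(K)\big)\big(\nabla_2(K_{D'})-\nabla_2(K)\big)-\big(\nabla_4(K_{DD'})-\nabla_4(K_D)-\nabla_4(K_{D'})+\nabla_4(K)\big).$$
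*In particular it is an invariant of the link $K\cup\partial D\cup\partial D'$. It vanishes if $\partial D$ bounds a disc disjoint from $K\cup\partial D'$.*

*Proof:* Changing one crossing of a full twist undoes the twist, and smoothing that crossing cuts the band. The skein relation shows that a twist adds $\epsilon z\nabla(\text{cut link})$ to $\nabla$, for a universal sign $\epsilon$.

Put $p=\mathrm{lk}(A,A')$, $u=\mathrm{lk}(A,B)$ and $u'=\mathrm{lk}(A',B)$. For a link of two components, $\nabla_1$ is the linking number. So the two factors in the statement are $\epsilon(p+u)$ and $\epsilon(p+u')$.

Applying the skein relation twice, the last bracket is $\nabla_2(A\cup B\cup A')$. By [Ho] this equals $pu+pu'+uu'$. Finally,
$$(p+u)(p+u')-(pu+pu'+uu')=p^2.$$

Under the last hypothesis of the lemma, $K_D=K$ and $K_{DD'}=K_{D'}$, so the expression is zero. ∎

**(5.3)** *A thin figure-eight knot.* Fix an integer $H$, a box $Z=[-w,w]^2\times[\frac12,H-\frac12]$, and a polygonal arc $\kappa$ from $(0,0,0)$ to $(0,0,H)$, with these properties:

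- The first and last sides of $\kappa$ are vertical, and the other sides lie in the interior of $Z$.
- The pair $(Z,\kappa\cap Z)$ is a ball containing a figure-eight knotted arc.
- Every side rises or falls by exactly $1$.

To obtain them, take a model with no horizontal side and with vertices at rational heights, rescale the heights to integers, and subdivide.

For small $\eta>0$, replace each side $(y,\pm1)\in\mathbf R^2\times\mathbf R$ by the unit vector $(\eta y,\pm\sqrt{1-\eta^2|y|^2})$. This gives a path $\kappa_\eta$ with unit sides. Let $Z_\eta$ be the box $Z$ shrunk horizontally by the factor $\eta$.

If this shrinking is undone, $\kappa_\eta$ becomes an $O(\eta^2)$ perturbation of $\kappa$. So $(Z_\eta,\kappa_\eta\cap Z_\eta)$ is again a figure-eight pair. As $\eta\to0$, the path $\kappa_\eta$ shrinks onto the vertical segment of length $H$, and its endpoint tends to $(0,0,H)$.

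**(5.4)** *The fusion.* Let $L=L_1\cup\dots\cup L_r$ be a link of oriented polygons, missing the origin, with $m_0$ sides in all. Assume that its side lengths lie in $1+\sigma\mathbf Z$, with $\sigma$ irrational, and that some linking number is nonzero. Choose a vertex $p_a$ of each $L_a$, and a number $R_a\ge|p_a|$.

First discard every component whose linking numbers with all the others vanish. At least two components remain. In (5.4) and (5.5), the indices $a,b$ refer to these.

Fix a unit equilateral triangle $\tau$ with a vertex at the origin. Choose distinct unit vectors $u_a$ such that the segments $I_a=[0,Hu_a]$ miss $L$ and meet $\tau$ only at $0$. Almost every choice will do.

Join $Hu_a$ to $p_a$ by a *tent*: two straight legs, each of integer length $\lfloor(H+R_a)/2\rfloor+2$, divided into unit sides. When the tent is bent about the line through its endpoints, each leg sweeps out part of a circular cone. A segment either meets such a cone in at most two points or lies on a ruling. Away from the endpoints of the tent, it therefore meets only finitely many positions of the tent. So we can choose the tents one after another, each meeting $L$, the segments $I_b$ and the earlier tents only at its own endpoints.

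Now replace $I_a$ by a copy of $\kappa_\eta$ with axis $u_a$, and move the tent continuously to follow its endpoint. We obtain a path $\gamma_a$ with unit sides from $0$ to $p_a$, and a box $Z_a$. For small $\eta$:

- the sets $\gamma_a\cup L_a$ meet one another only at $0$;
- the boxes $Z_a$ are disjoint;
- $Z_a$ meets $\tau\cup\bigcup_b(\gamma_b\cup L_b)$ only in the knotted arc of $\gamma_a$.

Let $W$ be the closed polygon which, for each $a$ in turn, goes out along $\gamma_a$, around $L_a$, and back along $\gamma_a$. If necessary, let it also go around $\tau$, so that its number of sides is odd. This number is at most
$$m_0+3+\sum_a(2R_a+c),\tag{$*$}$$
where $c$ is an absolute constant.

Every signed sum of the side lengths of $W$ is an odd integer plus an integer multiple of $\sigma$. So these lengths are generic. By (2.4), there are embedded polygons with the same side lengths arbitrarily close to $W$. We let $K(L)$ be one of them, close enough for the statements that follow.

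Remove from $Z_a$ a thin tube around the knotted arc. What is left is a figure-eight knot exterior $X_a$, disjoint from $W$ and hence from $K(L)$. The torus $T_a=\partial X_a$ bounds, on its other side, a solid torus $V_a\subset S^3$ containing $K(L)$.

The end of the tube nearer the origin is a meridian disc $D_a$ of $V_a$. The polygon $W$ crosses it transversally twice, in opposite directions, so it is a band disc for $K(L)$.

Let $A_a$ be the component cut off by $D_a$ on the side of $L_a$. It is close to the loop which starts at $D_a$, follows $\gamma_a$, goes around $L_a$ and returns. These loops are pairwise disjoint, and as $1$-cycles they are equal to the $L_a$. Therefore
$$\mathrm{lk}(A_a,A_b)=\mathrm{lk}(L_a,L_b)\qquad(a\ne b).$$
Moreover, each pair $D_a,D_b$ satisfies the hypotheses of (5.1). Notice that we need no control over the way the perturbation entangles the two copies of $\gamma_a$, or the strands near the origin.

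Recall that a knot exterior contains a minimal family of disjoint incompressible tori cutting it into Seifert fibred and atoroidal pieces, and that this family is unique up to isotopy ([JS], [Jo]; see [Ha, Theorem 1.9]). We call its members the *JSJ tori*.

**(5.5) Lemma.** *The JSJ tori of the exterior $E$ of $K(L)$ may be chosen to include all the $T_a$.*

*Proof:* Let $Y$ be $E$ minus the interiors of the $X_a$. Suppose that $T_a$ has a compressing disc in $Y$. This is a meridian disc of $V_a$, so its boundary is isotopic in $T_a$ to $\partial D_a$. Then $\partial D_a$ bounds a disc disjoint from $K(L)$ and from all the other $\partial D_b$. By (5.2), $\mathrm{lk}(L_a,L_b)=0$ for all $b$. But such components were discarded.

So each $T_a$ is incompressible in $Y$, as it is in $X_a$. By the usual innermost disc argument, the $T_a$ are incompressible in $E$. It follows that $Y$ is irreducible. It is not a product $T^2\times I$, since it has at least three boundary components.

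The $T_a$ and the JSJ tori of $Y$ cut $E$ into Seifert fibred and atoroidal pieces. Pass to a minimal subfamily with this property. No $T_a$ can be dropped. Indeed, the resulting piece would contain $T_a$ as an essential torus, and it could not be Seifert fibred because $X_a$ is hyperbolic. ∎

**(5.6) Proposition.** *There is an absolute constant $c_1$ with the following property. Fix $r$, $m$ and a knot type $K$. Let $L$ run over the ordered $r$-component links for which (5.4) yields a polygon of type $K$ with at most $m$ sides. Then the matrix $\big(|\mathrm{lk}(L_a,L_b)|\big)_{a\ne b}$ takes at most $(c_1m^2)^r$ values.*

*Proof:* We may assume that $s(K)\le m$. Then $K$ has a diagram with fewer than $m^2$ crossings, so its exterior has a triangulation with $O(m^2)$ tetrahedra [HLP, §7]. By Kneser–Haken finiteness (see the proof of [Ha, Proposition 1.7]), the number of disjoint, nonparallel, closed incompressible surfaces in a knot exterior is at most linear in the number of tetrahedra. So the number $h$ of JSJ tori satisfies $h+1\le c_1m^2$.

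Fix a representative of $K$ and its JSJ tori. Each of them bounds a solid torus containing $K$. Draw on each torus a meridian of that solid torus.

Given $L$, by (5.5) and uniqueness there is an isotopy taking $K(L)$ to this representative, the $T_a$ to some of the JSJ tori, and the $\partial D_a$ to their meridians. Record, for each of the $r$ indices, either the torus to which $T_a$ is taken or the fact that $L_a$ was discarded. There are at most $(h+1)^r$ possible records.

The record determines the matrix. Discarded components have zero rows. For any other pair of indices, the record determines the link $K\cup\partial D_a\cup\partial D_b$, and (5.2) gives $\mathrm{lk}(L_a,L_b)^2$. ∎

## 6. The two stick numbers

**(6.1) Theorem.** *As $m\to\infty$, uniformly for $1\le q\le m$,*
$$\log N(m,q)=m\log(qm^2)+o(m\log m).$$

*Proof:* The upper bound is (3.2). For the lower bound, fix an integer $k>c+15$, where $c$ is the constant in $(*)$, and let $m$ be large. Put
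$$M=\Big\lfloor\frac m{k^3}\Big\rfloor,\qquad n=\Big\lfloor\frac{m-3-12m/k}{k+c+2}\Big\rfloor .$$
Then $m\big(1-\frac{c+15}{k}\big)\le nk\le m$. Take $\mathcal F$ from (4.3).

For each $(P_1,\dots,P_n)\in\mathcal F^n$, form a link $L$ from the $P_a$ and the detectors. To do so, translate all these polygons by small generic vectors, so that they become pairwise disjoint and miss the origin. This does not change the linking numbers between the $P_a$ and the detectors. By (4.3) b), different $n$-tuples give different matrices of absolute linking numbers. The number $r$ of components is the same for all $n$-tuples, and
$$r\le n+4kM\le 2m/k.$$

Apply (5.4), with $R_a=1$ for the $P_a$ and $R_a=k$ for the detectors. By $(*)$, the number of sides of $K(L)$ is at most
$$3+n(k+2+c)+4kM(3+2k+c)\ \le\ 3+n(k+c+2)+12m/k\ \le\ m.$$
Its side lengths belong to $\{1+i\sigma\mid 0\le i<q\}$. By (5.6),
$$N(m,q)\ \ge\ \frac{\big(\min(q,g)^k\,g^{2k-6}\big)^n}{(c_1m^2)^{2m/k}}.$$

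Now $g\ge\varepsilon_k'm$ for some $\varepsilon_k'\in(0,1)$. Since $q\le m$, also $\min(q,g)\ge\varepsilon_k'q$. Taking logarithms, and using $\log(qm^2)\le3\log m$, we get
$$\log N(m,q)\ \ge\ m\log(qm^2)-\frac{3c+55}{k}\,m\log m-O_k(m).$$
The error term does not depend on $q$, and $k$ may be taken as large as we please. ∎

**(6.2) Corollary.** *Let $0<\varepsilon<1$ and let $m$ be large. Among the knot types with $s(K)\le m$, all but a proportion at most $m^{-\varepsilon m/2}$ have both of the following properties:*

*a) $e(K)>(3/2-\varepsilon)\,m$;*

*b) every polygon of type $K$ with at most $m$ sides has more than $m^{1-\varepsilon}$ different side lengths.*

*In particular, $e(K)>s(K)$ for infinitely many knots.*

*Proof:* By (6.1), there are $N(m,m)=m^{3m+o(m)}$ knot types with $s(K)\le m$. By (3.2), at most $m^{(3-2\varepsilon)m+o(m)}$ knot types fail a), and at most $m^{(3-\varepsilon)m+o(m)}$ fail b). ∎

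The discrepancy between the two invariants is nevertheless bounded.

**(6.3) Theorem.** *For every knot, $e(K)\le4s(K)$.*

*Proof:* We may assume that $K$ is nontrivial. Take a representative with $s(K)$ sides and no four vertices coplanar. The lines of nonadjacent sides are skew, and the unit directions $u_i$ of the sides are pairwise nonparallel.

Choose unit vectors $w_i\perp u_i$ such that the segments $J_i=[u_i,u_i+w_i]$ are pairwise disjoint, and such that $u_{i+1}$ is not in the span of $u_i$ and $w_i$. If the $w_i$ are chosen in turn, only finitely many choices are excluded at each step. Observe that $J_i$ misses $[0,u_j]$ for $j\ne i$, since it meets the closed unit ball only at $u_i$.

Shrink the polygon towards the origin by a factor $\eta$. Consider the plane through the $i$th side spanned by $u_i$ and $w_i$, with coordinates in which that side runs from $O=(0,0)$ to $V=(\ell_i,0)$. For small $\varphi\ge0$, put
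$$A=(\cos\varphi,\sin\varphi),\qquad B=(1+\ell_i,0),$$
and let $C$ be the point of the upper half-plane at distance $1$ from both $A$ and $B$. The path $OACBV$ has four unit sides. Let $E_i$ be the union of the triangles $OAB$ and $ACB$. For small $\varphi>0$ it is a disc, bounded by this path and the side $OV$.

First take $\varphi=0$. As $\eta\to0$, the triangle $ACB$ tends to $J_i$, and the segment $OB$ tends to $[0,u_i]$. The segments $OB$ lie on the lines of the sides. So for small $\eta$ the sets $E_i$ are disjoint, except that consecutive ones share a vertex of the polygon. Fix such an $\eta$.

This remains true for small $\varphi>0$. For the triangles $OAB$ of $E_{i+1}$ and $E_i$, note that the first lies in a narrow cone around $u_{i+1}$, which meets the plane of $E_i$ only at the common vertex. All other pairs of triangles from different discs stay disjoint by compactness.

Pushing each side across its disc is therefore an isotopy. It ends at an equilateral polygon with $4s(K)$ sides. ∎

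**(6.4) Corollary.** $\displaystyle\ \frac32\le\limsup_{s(K)\to\infty}\frac{e(K)}{s(K)}\le4$.

*Proof:* The upper bound is (6.3). The knots of (6.2) a) give the lower bound, since their stick numbers tend to infinity by (6.3). ∎

## 7. Remarks and open problems

**(7.1)** What is the value of the limit superior in (6.4)? Both exponents in (6.1) are exact, so comparing the two total counts cannot give more than $3/2$.

**(7.2)** Our proof exhibits no particular knot with $e(K)>s(K)$. It would be interesting to name one, and to know the least stick number at which this happens.

**(7.3)** The knots constructed in §5 are satellites, because we use essential tori to mark the bands. Do the exponents $2$ and $3$ persist if only hyperbolic knots are counted?

**(7.4)** The proof of (3.2) applies to any single fibre $\mathrm{Pol}(\alpha)$ of the moment map, and shows that it contains at most $(Cm^2)^m$ knot types. So for large $m$, no choice of $m$ lengths suffices to make all knots of stick number at most $m$. One needs at least $m^{m-o(m)}$ different vectors $\alpha$. Which $\alpha$ gives the most knots?

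**(7.5)** Can the factor $m^{o(m)}$ in (6.1) be replaced by one that is exponential in $m$, as it can be in the upper bound?
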